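\documentclass[11pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amssymb,amsthm,mathrsfs,enumitem}
\usepackage{hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\D}{\mathscr D}
\newcommand{\Sf}{\mathscr S}
\newcommand{\B}{\mathscr B}
\newcommand{\F}{\mathscr F}
\newcommand{\Hh}{\mathscr H}
\newcommand{\uu}{\mathbf u}
\newcommand{\eps}{\varepsilon}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}

\begin{document}

\title[Compressible water waves up to the sonic limit]{Compressible steady water waves at every Mach number up to the sonic limit}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct periodic and solitary gravity waves for the two-dimensional free boundary isentropic Euler equations. The adiabatic index, the wavelength, the maximal Mach number $M\in[0,1]$, and the ratio $\omega\in[0,1)$ of crest speed to trough speed can all be prescribed. When $\omega=0$ we obtain compressible waves of greatest height, with a $120^\circ$ corner at each crest. When $M=1$ we obtain weak solutions that are sonic at the trough. The periodic subsonic waves lie on global families that can end only in one of these two ways. The main ingredients are new a priori estimates, which show in particular that no subsonic periodic wave overhangs.
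\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

For incompressible water, the existence theory of steady irrotational gravity waves is classical. A family of periodic waves joins the uniform stream to a wave of greatest height \cite{KN78,Toland}, that wave has a $120^\circ$ corner at its crest \cite{AFT,Plotnikov}, and solitary waves arise in the long-wave limit \cite{AT}. Compressibility has been known to matter in the ocean since the work of Longuet-Higgins on microseisms \cite{LH}, but the corresponding nonlinear theory is very recent.

Ramadan and Walsh \cite{RW} showed that nondegenerate incompressible periodic and solitary waves persist at small Mach number. They also continued the periodic waves globally in the Mach number \cite[Theorem 1.5]{RW}. Along their curve one of four things happens: a norm of the solution or the conformal description of the domain blows up, a sonic point forms, a stagnation point forms, or the curve closes into a loop. Any of these might happen early, so the theorem does not guarantee a wave at a prescribed Mach number. In another direction, Du and Yang \cite{DY} proved the Stokes conjecture at stagnation points of subsonic solutions. To our knowledge, no periodic or solitary irrotational compressible wave with such a point was known to exist.

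The purpose of this paper is to prove existence in the whole subsonic range and at its endpoints.

\subsection{Governing equations}

We consider steady irrotational flow in a domain $\D\subset\R^2$ between a flat bed $\B$ and a free surface $\Sf$. The equation of state is that of \cite{RW}: up to an additive constant, the pressure is proportional to $\rho^\gamma$, where $\gamma\ge1$, and it vanishes on $\Sf$. Our units are the least depth of the fluid, the relative speed on $\Sf$ at that depth, and the density on $\Sf$. Thus $\B=\{y=-1\}$ and $\inf_\Sf y=0$.

Let $\uu=(u,v)=\nabla\phi$ be the relative velocity, $q=|\uu|$ the speed, and $h$ the enthalpy, normalized to vanish on $\Sf$. The density, pressure, and sound speed are
\begin{equation}\label{state}
\rho=R(h):=\big(1+(\gamma-1)M^2h\big)^{\frac1{\gamma-1}},\qquad p=P(h):=\int_0^hR,\qquad c^2=\frac1{M^2}+(\gamma-1)h,
\end{equation}
with $R(h)=e^{M^2h}$ if $\gamma=1$. Here $M$ is the \emph{Mach number} at the trough. The incompressible case is $M=0$, where we read $c^{-2}=0$. The steady Euler equations become
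\begin{equation}\label{euler}
\left\{\begin{aligned}
\nabla\cdot(\rho\uu)=0,\quad \tfrac12q^2+h+gy&=\tfrac12&&\text{in }\D,\\
\uu\cdot\nu&=0&&\text{on }\Sf\cup\B,\\
h&=0&&\text{on }\Sf,
\end{aligned}\right.
\end{equation}
where $\nu$ is the outward normal and $g=1/F^2>0$ is the inverse square of the Froude number.

A \emph{regular periodic wave} is a solution for which $\Sf$ is an embedded $C^2$ curve, $\phi\in C^2(\overline\D)$, both $\D$ and $\uu$ are $2\Lambda$-periodic in $x$, and
\[
\rho>0\ \text{ and }\ q<c\quad\text{on }\overline\D,\qquad q>0\quad\text{on }\Sf.
\]
It is a \emph{Stokes wave} if in addition $\Sf$ is a graph $y=\eta(x)$, the functions $\eta$ and $u$ are even in $x$, $v$ is odd, $u>0$, and
\[
v<0\quad\text{in }\D^+:=\D\cap\{0<x<\Lambda\}.
\]
We write $\omega$ for the speed at the crest $(0,\eta(0))$. By \eqref{euler}, the height of the wave is
\begin{equation}\label{height}
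H:=\eta(0)=\frac{1-\omega^2}{2g}.
\end{equation}

For limiting waves we need a weaker notion. A \emph{weak solution} consists of Lipschitz functions $\eta$ and $\phi$ such that $h$, defined by Bernoulli's law in \eqref{euler}, is nonnegative, and
\begin{equation}\label{weak}
\int_\D\rho\uu\cdot\nabla\zeta=0,\qquad\int_\D(\rho\uu\otimes\uu+pI):\nabla\boldsymbol\zeta=\int_\D g\rho\,\zeta_2
\end{equation}
for all $\zeta$ and $\boldsymbol\zeta=(\zeta_1,\zeta_2)$ of class $C^1_c(\R^2)$ with $\zeta_2=0$ on $\B$. The test functions need not vanish on $\Sf$, so \eqref{weak} includes the boundary conditions.

\subsection{Statement of results}

In our main theorem, $\Lambda=\infty$ corresponds to solitary waves.

\begin{theorem}[Existence in the full range]\label{main}
Let $\gamma\ge1$, $M\in[0,1]$, $\Lambda\in(0,\infty]$, and $\omega\in[0,1)$. For some $g\ge(1+3\omega^2)/4$, there is a weak solution of \eqref{euler} with $0<u\le q\le1$ almost everywhere and the following properties. The profile $\eta$ is even, satisfies \eqref{height} and $|\eta'|\le16$, and is nonincreasing on $[0,\Lambda)$ with limit $0$ at $\Lambda$. If $\Lambda<\infty$, the wave is $2\Lambda$-periodic. If $\Lambda=\infty$, then $\uu(\,\cdot+x_0,\cdot\,)\to(1,0)$ in $L^1_{\rm loc}$ as $x_0\to\pm\infty$.
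\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(Subsonic waves)} If $M<1$, the wave is smooth up to the boundary, except at the crests when $\omega=0$. Moreover, $\eta'<0$ on $(0,\Lambda)$ and $\sup_\D q/c=M$. For $\Lambda=\infty$, the far-field limit is uniform.
\item \textup{(Sonic waves)} If $M=1$, the smoothness and strict monotonicity in \textup{(a)} hold above the line $y=0$, and $q/c\to1$ along $\Sf$ as $\eta\to0$. If also $\gamma>1$, the wave is smooth and subsonic on $\overline\D\setminus\Sf$.
\item \textup{(Extreme waves)} If $\omega=0$, the crest is a stagnation point and $\eta'(x)\to\mp1/\sqrt3$ as $x\to0^\pm$.
\end{enumerate}
\end{theorem}

The next theorem describes how the periodic waves are connected. The topology is specified in Section~\ref{bif section}.

\begin{theorem}[Global families]\label{global}
Fix $\gamma\ge1$ and $\Lambda<\infty$.
\begin{enumerate}[label=\rm(\alph*)]
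\item \textup{(Fixed Mach number)} For each $M\in[0,1)$, a continuous curve of Stokes waves, parameterized by $s\in(0,\infty)$, bifurcates from a uniform flow and satisfies $\omega(s)\to0$ as $s\to\infty$.
\item \textup{(Fixed crest speed)} For each $\omega\in(0,1)$, there is a connected set of Stokes waves on which $M$ takes every value in $[0,1)$.
\item \textup{(Fixed fluid and depth)} Let $\sigma>0$, and suppose that $\sigma<1$ or $\gamma=1$. A continuous curve of Stokes waves with $gM^2=\sigma$ bifurcates from a uniform flow, and
\[
\min\{\omega(s),\,1-M(s)\}\to0\qquad\text{as }s\to\infty.
\]
If $\sigma<1/4$, then $\omega(s)\to0$. If $\gamma=1$ and $\sigma$ is large in terms of $\Lambda$, then $M(s)\to1$.
\end{enumerate}
The curves in \textup{(a)} and \textup{(c)} admit local real-analytic reparameterizations. Whenever $\omega(s)\to0$, a subsequence converges to an extreme wave as in Theorem~\ref{main}.
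\end{theorem}

\begin{remark}
Part (b) is the counterpart of \cite[Theorem 1.5]{RW}. It needs no nondegeneracy hypothesis, and only the sonic alternative remains. It does not concern the same curve: we hold different quantities fixed, and we do not prescribe the incompressible wave at which the family starts.

In part (c), $\sigma$ is the dimensional gravity times the trough depth, divided by the squared sound speed at the surface. For sea water, $\sigma<1/4$ holds at all depths up to about $57$ km. The hypothesis that $\sigma<1$ or $\gamma=1$ serves only to make the bifurcation point subsonic.
\end{remark}

Both theorems rest on the following estimates, which require neither symmetry nor monotonicity.

\begin{theorem}[A priori estimates]\label{apriori}
Every regular periodic wave satisfies the following.
\begin{enumerate}[label=\rm(\alph*)]
\item \textup{(No overhanging)} The surface $\Sf$ is a graph $y=\eta(x)$, and $|\eta'|<16$.
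\item \textup{(Maximal Mach number)} On $\overline\D$ we have $p\ge0$, $q\le1$, and $q/c\le M$.
\item \textup{(Regularity)} If $M\le1-\delta$, $\min_\Sf q\ge\delta$, and $g\le1/\delta$, then for every $k$ the $C^k$ norms of $\eta'$ and $\uu$ are bounded in terms of $k$, $\gamma$, and $\delta$.
\end{enumerate}
\end{theorem}

\begin{remark}
Part (a) settles, for subsonic waves, the question of overhanging left open in \cite[Remark 1.6]{RW}. Part (c) supplies the bootstrap estimate that was unavailable there. For incompressible flow, the link between overhanging and the pressure is due to Spielvogel \cite{Spielvogel}; see also Strauss and Wheeler \cite{SW}. We do not expect the constant $16$ to be close to sharp, in view of Amick's bound of $31.15^\circ$ for incompressible Stokes waves \cite{Amick}.
\end{remark}

\begin{remark}
When $M=1$, we do not determine the regularity at the trough, and we do not exclude a flat segment there. We make no claims about uniqueness, about flows with supersonic regions, or about the two-phase fronts of \cite{RW}.
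\end{remark}

\subsection{Plan of the article}

Section~\ref{prelim section} records a variational formulation and two abstract continuation results. In Section~\ref{apriori section} we prove Theorem~\ref{apriori}. The key fact is that the enthalpy is a strict supersolution of an elliptic equation, in a quantitative form that survives as $M\to1$. Section~\ref{stokes section} bounds the Froude number of Stokes waves from both sides and shows that their crests cannot flatten. Theorem~\ref{global} is proved in Section~\ref{bif section}. Finally, Section~\ref{limit section} obtains the extreme, solitary, and sonic waves as limits.

\section{Preliminaries}\label{prelim section}

\subsection{Notation}

Unless stated otherwise, $C$ and $\eps_j$ denote positive absolute constants. We write $\uu=q(\cos\theta,\sin\theta)$ and
\[
z:=\frac1{2g}-y,\qquad Z(x):=\frac1{2g}-\eta(x).
\]
Then $q^2/2+h=gz$ in $\D$, and $q^2=2gZ$ on $\Sf$. The stream function $\psi$ satisfies $\nabla\psi=\rho(-v,u)$. It vanishes on $\B$ and equals the mass flux $m$ on $\Sf$.

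For $M\le1$ and $h\ge0$, \eqref{state} gives $c\ge1$ and $1\le R\le e^h$. The function $P$ is convex, and $P/R$ is strictly increasing because $(P/R)'=1-p/(\rho c^2)>0$.

\subsection{The height function}

Fix $y$, and regard $h$ as a function of $q$ through Bernoulli's law. The subsonic speeds form an interval beginning at $0$. On this interval, $j:=\rho q$ satisfies
\begin{equation}\label{mono}
\partial_qj=\rho(1-q^2/c^2)>0,\qquad\partial_q(p+\rho q^2)=q\,\partial_qj.
\end{equation}
Hence $p+\rho q^2=G(j,y)$ for a function $G$ that is analytic in $(j,y,g,M)$, with
\[
G_j=q,\qquad G_{jj}=\frac1{\rho(1-q^2/c^2)},\qquad G_y=-g\rho.
\]

When $u>0$ we can use the Dubreil-Jacotin variables, as in \cite{CS}. Write $y=Y(x,\psi)$, so that $Y_x=v/u$ and $Y_\psi=1/(\rho u)$, and set
\[
W(\xi,\tau,y):=\tau\,G\big(\sqrt{1+\xi^2}/\tau,\,y\big).
\]
At $(\xi,\tau,y)=(Y_x,Y_\psi,Y)$ we have $W_\xi=v$, $W_\tau=p$, and $W_y=-g/u$. The Hessian of $W$ in $(\xi,\tau)$ is the positive definite form
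\begin{equation}\label{hessian}
\tau^{-1}G_{jj}\,(\sin\theta\,\dot\xi-j\dot\tau)^2+q\cos^3\theta\,\dot\xi^2.
\end{equation}
Conversely, any $Y$ with $Y_\psi>0$ and $j$ in the subsonic range defines a flow that satisfies conservation of mass and Bernoulli's law. For this flow, $\partial_xW_\xi+\partial_\psi W_\tau-W_y$ equals the vorticity $v_x-u_y$. So \eqref{euler} is equivalent to the conormal problem
\begin{equation}\label{DJ}
\partial_xW_\xi+\partial_\psi W_\tau=W_y\quad\text{for }0<\psi<m,\qquad W_\tau|_{\psi=m}=0,\qquad Y|_{\psi=0}=-1.
\end{equation}

\subsection{Global continuation}

We use the following version of analytic global bifurcation theory \cite{BT}, due to Chen, Walsh, and Wheeler \cite[Theorem 6.1]{CWW}.

\begin{theorem}[Analytic continuation]\label{cww}
Let $\mathscr W,\mathscr Z$ be Banach spaces, and let $\mathcal U\subset\mathscr W$ be open with $X_*\in\partial\mathcal U$. Let $\Hh\colon\mathcal U\times(0,1)\to\mathscr Z$ be real analytic, with $\Hh_X$ Fredholm of index $0$ at each zero. Suppose that $\mathscr C_{\rm loc}=\{(\tilde X(\lambda),\lambda):0<\lambda<\lambda_0\}$ is a continuous curve of zeros along which $\Hh_X$ is invertible, and that $\tilde X(\lambda)\to X_*$ as $\lambda\to0$.

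Then $\mathscr C_{\rm loc}$ lies in a continuous curve of zeros $\{(X(s),\lambda(s)):s>0\}$ that admits local analytic reparameterizations and stays outside $\mathscr C_{\rm loc}$ for large $s$. Put
\[
N(s):=\|X(s)\|+\frac1{\operatorname{dist}(X(s),\partial\mathcal U)}+\frac1{\lambda(s)(1-\lambda(s))}.
\]
Either $N(s)\to\infty$ as $s\to\infty$, or there are $s_n\to\infty$ such that $N(s_n)$ is bounded and $X(s_n)$ has no convergent subsequence.
\end{theorem}

We also use the mod $2$ degree \cite{Smale,ET}. It is defined for smooth Fredholm maps of index $0$ with compact zero set, and depends only on the map near its zeros. It counts the zeros mod $2$ when they are nondegenerate. It is constant along smooth homotopies of such maps whose total zero set is compact.

\section{A priori estimates for periodic waves}\label{apriori section}

Throughout this section we consider a regular periodic wave. By elliptic regularity, $\phi$ is smooth in $\D$.

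\subsection{Maximum principles}

Let $K:=q^2/2$ and $\mathcal A:=\Delta-c^{-2}(\uu\otimes\uu):D^2$, which is elliptic because $q<c$. From \eqref{euler},
\begin{equation}\label{accel}
(\uu\cdot\nabla)\uu=\nabla K=-\nabla h-g\mathbf e_2,\qquad\Delta\phi=-c^{-2}\,\uu\cdot\nabla h.
\end{equation}
Inserting these into $\Delta K=|D^2\phi|^2+\uu\cdot\nabla\Delta\phi$ yields
\begin{equation}\label{key}
\mathcal AK=-\mathcal Ah=|D^2\phi|^2-c^{-2}\,\nabla K\cdot\nabla h+(\gamma-1)c^{-4}(\uu\cdot\nabla h)^2.
\end{equation}

\begin{lemma}[Pressure and speed]\label{max lemma}
We have $h\ge0$ and $q\le1$ on $\overline\D$, and $a:=-\partial_\nu h>0$ on $\Sf$. Moreover, $\min_\Sf u\le u\le\max_\Sf u$.
\end{lemma}

\begin{proof}
By \eqref{key},
\[
\mathcal Ah-c^{-2}\nabla K\cdot\nabla h\le0\le\mathcal AK+c^{-2}\nabla h\cdot\nabla K.
\]
On $\B$ we have $K_y=uv_x=0$, and hence $h_y=-g$. The strong maximum principle and Hopf's lemma show that $h$ attains its minimum only on $\Sf$, and that $a>0$. They also show that $K$ attains its maximum on $\Sf$, where $2K=1-2gy\le1$.

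Differentiating conservation of mass in $x$ gives
\begin{equation}\label{u eq}
\nabla\cdot\big(\rho(I-c^{-2}\uu\otimes\uu)\nabla u\big)=0,
\end{equation}
with vanishing conormal derivative on $\B$. The last claim is the weak maximum principle for this problem.
\end{proof}

Replacing $\phi$ by $-\phi$ if necessary, we may assume that $\nu=(-\sin\theta,\cos\theta)$ on $\Sf$. Let $\ell$ be arc length on $\Sf$ in the direction of the flow. Since $\nabla h=-a\nu$ there, \eqref{accel} gives
\begin{equation}\label{surface}
q^2\theta_\ell=a-g\cos\theta,\qquad q\,u_\ell=-a\sin\theta\qquad\text{on }\Sf.
\end{equation}

\begin{lemma}[No overhanging]\label{graph lemma}
We have $\cos\theta>0$ on $\Sf$. In particular, $\Sf$ is a graph.
\end{lemma}

\begin{proof}
A continuous branch of $\theta$ along $\Sf$ is periodic, by the Gauss--Bonnet theorem on the flat annulus $\D/2\Lambda\mathbb Z$. By \eqref{surface}, $\theta_\ell>0$ wherever $\cos\theta=0$. A periodic function cannot cross a level only upward, so $\cos\theta$ never vanishes. It equals $1$ at a highest point of $\Sf$.
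\end{proof}

\subsection{A bound on the slope}

The next lemma is a quantitative form of Hopf's lemma whose constants do not depend on $M$.

\begin{lemma}[Barrier]\label{barrier}
Let $B$ be an open disk with center $X_0$ and radius $r$ that lies below $\Sf$. It may cross the bed. Suppose that $z\le\bar z$ on $B$, and that $\eps\in(0,1/2)$ satisfies
\[
4\eps\bar z<r(1-\eps)(1-2\eps).
\]
Then $h\ge b:=\eps g\,(r^2-|X-X_0|^2)/(2r)$ at all points $X\in B\cap\overline\D$.
\end{lemma}

\begin{proof}
Suppose that $h-b$ has a negative minimum on $\overline{B\cap\D}$. It is not attained on $\partial B$, where $b=0$. Nor is it attained on $\B$, where $(h-b)_y\le-g+\eps g<0$.

At an interior minimum, $|\nabla h|=|\nabla b|\le\eps g$. Hence $|\nabla K|\ge(1-\eps)g$, and in particular $q>0$. Using $|D^2\phi|\ge|\nabla K|/q$ and $c^{-2}\le q^{-2}$ in \eqref{key}, and then $q^2\le2g\bar z$, we get
\[
\frac{(1-\eps)(1-2\eps)g^2}{2g\bar z}\le\frac{|\nabla K|(|\nabla K|-|\nabla h|)}{q^2}\le-\mathcal Ah\le-\mathcal Ab\le\frac{2\eps g}r.
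\]
This contradicts the choice of $\eps$.
\end{proof}

\begin{proposition}[Slope]\label{slope}
We have $\cos\theta\ge1/16$ on $\Sf$.
\end{proposition}

\begin{proof}
Let $\cos\theta$ attain its minimum $\delta$ on $\Sf$ at $x=x_*$, and suppose that $\delta<1/16$. Reflecting and rescaling lengths, we may assume that $Z'(x_*)>0$ and $Z(x_*)=1$. We work in the $(x,z)$-plane, where the fluid lies in $\{z>Z(x)\}$. At $x_*$ we have $\theta_\ell=0$, so $a=g\delta$ by \eqref{surface}. We will contradict this by placing a disk of radius $1/2$ under that point.

\emph{Step 1.} Let $(x_1,x_*]$ be the maximal interval on which $Z'>0$. By \eqref{surface}, $u$ increases along this arc, so $Z\cos^2\theta\le\delta^2$ on it. Hence $z_1:=Z(x_1)\le\delta^2$. Writing the arc as $x=\hat x(z)$, we also have $\hat x'\le\delta(z-\delta^2)^{-1/2}$ on $(\delta^2,1]$. Therefore
\[
\Pi(z):=x_*-2\delta\big(\sqrt{1-\delta^2}-\sqrt{z-\delta^2}\big)\le\hat x(z)\le x_*\qquad\text{for }\delta^2<z\le1.
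\]

\emph{Step 2.} For such $z$, follow the horizontal line to the left from $(\hat x(z),z)$ until it first meets $\Sf$ again, at $x=x'$. We compute the increment of $\phi$ along this chord, where $u\le\sqrt{2gz}$, and along the arc of $\Sf$ above it. The arc passes through depth $z_1$, so
\[
\sqrt{2gz}\,(\hat x(z)-x')\ge\int q\,d\ell\ge2\int_{z_1}^z\sqrt{2gt}\,dt\ge\tfrac43\sqrt{2gz}\,(z-z_1).
\]
Together with Step 1, this shows that
\begin{equation}\label{chord}
Z(x)<z\qquad\text{whenever }\ \delta^2<z\le1\ \text{ and }\ x_*-\tfrac43(z-\delta^2)<x<\Pi(z).
\end{equation}

\emph{Step 3.} Let $B$ be the disk of radius $1/2$ centered at $(x_*-\frac12\sqrt{1-\delta^2},\,1+\frac\delta2)$. It is tangent to $\Sf$ at $(x_*,1)$. The affine function $\frac35(x-x_*)+\frac45(z-\delta^2)$ has unit gradient and is at least $1/2$ at the center. So $x>x_*-\frac43(z-\delta^2)$ on $B$.

The right half of $\partial B$ is a graph over the $z$-axis with second derivative at most $-2$. It is tangent to $x=\Pi(z)$ at $z=1$, and $\Pi''>-2$ for $z\ge1/2$. So $x<\Pi(z)$ on $B$.

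By \eqref{chord}, the points of $B$ with $z\le1$ lie below $\Sf$. So do those with $x<x_*$ and $z>1$, by \eqref{chord} at $z=1$, because $B$ has diameter $1<\frac43(1-\delta^2)$. For $x\ge x_*$, the surface lies on or above its tangent line at $x_*$, since the slope is maximal there, while $B$ lies below that line. Thus all of $B$ lies below $\Sf$.

Lemma~\ref{barrier} applies with $r=1/2$, $\bar z=49/32$, and $\eps=1/16$. Comparing normal derivatives at the point of tangency gives $a\ge g/16>g\delta$, a contradiction.
\end{proof}

\subsection{Regularity}

The next lemma is local, and the value of the Bernoulli constant plays no role in it.

\begin{lemma}[Regularity]\label{reg}
Suppose that $M\le1$, $g\le1/\delta$, $|\eta'|\le16$, and the depth is at least $\delta$. Let $B$ be a disk of radius $\delta$ in which the solution is of class $C^2$ and satisfies
\[
\delta\le u\le q\le1/\delta,\qquad0\le h\le1/\delta,\qquad q^2\le(1-\delta)c^2.
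\]
Then, in the concentric disk of half the radius, the $C^k$ norms of $\uu$ and $\eta'$ are bounded in terms of $k$, $\gamma$, and $\delta$.
\end{lemma}

\begin{proof}
Constants here depend on $k$, $\gamma$, and $\delta$. The map $(x,y)\mapsto(x,\psi)$ is locally uniformly bi-Lipschitz. Along the solution, the derivatives of $W$ are bounded and \eqref{hessian} is uniformly positive.

Differentiating the weak form of \eqref{DJ} in $x$, we see that the bounded function $\xi=Y_x$ solves a uniformly elliptic linear equation in divergence form with bounded coefficients. It satisfies the natural boundary condition on $\psi=m$ and vanishes on $\psi=0$.

Let $E(r)$ be the integral of $|\nabla\xi|^2$ over the part of a disk of radius $r$ in the strip. We take the disk to be centered on the boundary, or else far enough from it that its double is interior. Test the equation with $\chi^2(\xi-\bar\xi)$, where $\chi$ is a cutoff and $\bar\xi$ is the mean of $\xi$ over the surrounding annulus, or $0$ at the bed. This bounds $E$ at a fixed scale. With Poincar\'e's inequality it also gives
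\[
E(r)\le C\big(E(2r)-E(r)\big)+Cr^2.
\]
Widman's hole-filling argument \cite{Widman} yields $E(r)\le Cr^{2\beta}$ for some $\beta>0$. By \eqref{DJ}, $|Y_{\psi\psi}|\le C(1+|\nabla\xi|)$. Morrey's lemma therefore bounds $\nabla Y$ in $C^\beta$.

Now the Schauder estimates for the Dirichlet and conormal problems \cite{GT,Lieberman} bound $\xi$ in $C^{1+\beta}$, and \eqref{DJ} bounds $Y_{\psi\psi}$ in $C^\beta$. Repeating this step gives all higher derivatives.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{apriori}]
Part (a) follows from Lemma~\ref{graph lemma} and Proposition~\ref{slope}. Part (b) follows from Lemma~\ref{max lemma}, because $h\ge0$ implies $c\ge1/M$. Under the hypotheses of (c), these results give $u\ge\delta/16$ and $h\le\frac12+g$, so Lemma~\ref{reg} applies at every point.
\end{proof}

\section{Uniform bounds for Stokes waves}\label{stokes section}

In this section we consider a Stokes wave, and write $\Sf^+:=\Sf\cap\{0<x<\Lambda\}$. We normalize $\phi$ to vanish on $x=0$. It then equals a constant $\Phi$ on $x=\Lambda$.

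\subsection{Comparison with uniform flows}

By conservation of horizontal momentum, the flow force $S:=\int_{-1}^{\eta(x)}(p+\rho u^2)\,dy$ is independent of $x$. For $0\le U\le1$, the uniform flow with speed $U$ and the same Bernoulli constant has enthalpy $h_U:=g+(1-U^2)/2$ on the bed. Its mass flux and flow force are
\[
\fm(U)=\frac{UP(h_U)}g,\qquad\fs(U)=\frac1g\Big(\int_0^{h_U}P+U^2P(h_U)\Big).
\]
Differentiating,
\begin{equation}\label{laminar}
g\,\fm'(U)=R(h_U)\Big(\frac{P(h_U)}{R(h_U)}-U^2\Big),\qquad\fs'(U)=U\fm'(U).
\end{equation}
The factor in parentheses is strictly decreasing in $U$. The following comparison is in the spirit of Keady and Norbury \cite{KN75}.

\begin{lemma}[Upper bound on the Froude number]\label{froude}
We have $\omega\le u\le1$, $m\le\fm(1)$, and $g\ge(1+3\omega^2)/4$. In particular, $H\le2$.
\end{lemma}

\begin{proof}
By \eqref{surface}, $u$ increases from $\omega$ to $1$ along $\Sf^+$. So $\omega\le u\le1$ by Lemma~\ref{max lemma}. Since $v=0$ on the lines $x=0$ and $x=\Lambda$, \eqref{mono} gives $m\le\fm(1)$ and $\fs(\omega)\le S\le\fs(1)$.

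Now $h_\omega=g(1+H)$ and $h_1=g$. By convexity, $P(gt)\ge tP(g)$ for $t\ge1$. So $\fs(\omega)\le\fs(1)$ implies
\[
gH(1+H/2)+\omega^2(1+H)\le1.
\]
By \eqref{height}, this says $H\le2(1-\omega^2)/(1+3\omega^2)$, which is the stated bound on $g$.
\end{proof}

\subsection{A stability inequality}

Let $A$ be the symmetric matrix with eigenvalue $1/\rho$ in the direction of $\uu$ and eigenvalue $1/(\rho(1-q^2/c^2))$ in the perpendicular direction. The next lemma is the analogue of the stability inequality for the Bernoulli free boundary problem \cite{CJK}.

\begin{lemma}[Stability]\label{stab}
If $\zeta$ is Lipschitz on $\overline{\D^+}$ and vanishes on $\partial\D^+\setminus\Sf^+$, then
\begin{equation}\label{stability}
\int_{\Sf^+}\frac g{q^2}\,\zeta^2\,dx+\int_{\Sf^+}\zeta^2\,d\theta\le\int_{\D^+}A\nabla\zeta\cdot\nabla\zeta.
\end{equation}
\end{lemma}

\begin{proof}
Let $f:=\psi_x=-\rho v$, which is positive in $\D^+$. The vector $(-v,u)$ is the gradient of $G(|\cdot|,y)$ at $\nabla\psi$, and $A$ is the corresponding Hessian. So $A\nabla f=(-v_x,u_x)$. On $\Sf$, the normal component of this vector is $K_x/q=-a\sin\theta/q$. Hence
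\begin{equation}\label{f eq}
\nabla\cdot(A\nabla f)=0\quad\text{in }\D,\qquad\nu\cdot A\nabla f=\frac a{q^2}f\quad\text{on }\Sf.
\end{equation}
Hopf's lemma gives $f>0$ on $\Sf^+$. Testing with $\zeta^2/(f+\eps)$,
\[
\int_{\Sf^+}\frac a{q^2}\frac f{f+\eps}\,\zeta^2\,d\ell=\int_{\D^+}A\nabla f\cdot\nabla\frac{\zeta^2}{f+\eps}\le\int_{\D^+}A\nabla\zeta\cdot\nabla\zeta.
\]
Now let $\eps\to0$ and use \eqref{surface}.
\end{proof}

In the rest of this section, $\zeta^2$ will rise from $0$ to $1$ and then fall back to $0$ along $\Sf^+$. Since $|\theta|<\pi/2$, an integration by parts then gives $\int\zeta^2\,d\theta\ge-\pi$.

\begin{lemma}[Nondegeneracy]\label{nondeg}
There are $\eps_1,\eps_2\in(0,1)$ such that
\[
Z(x)\ge\eps_1x\quad\text{for }0\le x\le\min\Big\{\Lambda,\frac1{8g}\Big\},\qquad u\ge\eps_2\min\{1,gz\}^{1/2}\quad\text{on }\overline\D.
\]
\end{lemma}

\begin{proof}
Fix $0<r\le\min\{\Lambda,1/(8g)\}$. If $2gZ(r)>1/4$, then $Z(r)>r$. Otherwise $\eta(r)\ge3/(8g)>r$. In that case take $\zeta=\sin(\pi x/r)\chi(y)$ for $0<x<r$, where $\chi$ rises linearly from $0$ at $y=\eta(r)-r$ to $1$ at $y=\eta(r)$ and is constant elsewhere.

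On the support of $\zeta$ we have $q^2\le2gz\le1/2$, so $A\le2I$. The support has area at most $17r^2$. Since $q^2\le2gZ(r)$ on the part of $\Sf$ involved, \eqref{stability} gives $r/(4Z(r))-\pi\le C$. This proves the first claim.

Next, fix $z_0>0$ with $gz_0\le\eps_1/16$. We show that $u\ge\eps_2\sqrt{gz_0}$ on $\overline\D\cap\{z\ge z_0\}$. The second claim follows, after decreasing $\eps_2$. On $\Sf$ we have $u\ge\sqrt{2gZ}/16$. By the minimum principle for \eqref{u eq}, it therefore suffices to treat the chord $\{z=z_0,\ |x|\le x_0\}$ under the crest, where $Z(x_0)=z_0$, if there is such a chord. The first claim gives $x_0\le z_0/\eps_1$.

The strip $T:=\{z_0/2<z<3z_0/2\}$ lies above $y=0$. In $T\cap\D$, the coefficients of \eqref{u eq} are bounded and elliptic with absolute constants. Extend them by the identity matrix to $T\setminus\D$. Let $k:=\sqrt{gz_0}/16$, and let $\tilde u$ equal $\min\{u,k\}$ in $T\cap\D$ and $k$ in $T\setminus\D$. Since $u\ge k$ on $\Sf\cap T$, the function $\tilde u$ is a positive weak supersolution in $T$.

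By the slope bound, $\tilde u=k$ on a fixed fraction of each small disk centered at the endpoint of the chord. Apply the weak Harnack inequality \cite[Theorem 8.18]{GT} along a chain of at most $C/\eps_1$ disks of radius $z_0/8$ centered on $\{z=z_0\}$. It gives $\tilde u\ge k/C$ on the chord.
\end{proof}

Integrating the second bound along the bed gives
\begin{equation}\label{Phi}
\eps_2\Lambda/2\le\Phi\le\Lambda.
\end{equation}

\subsection{A lower bound on the Froude number}

\begin{proposition}[Bound on $g$]\label{gbound}
Let $\Lambda_0>0$ and $M_0,\omega_0<1$. For Stokes waves with $\Lambda\ge\Lambda_0$ and with either $M\le M_0$ or $\omega\le\omega_0$, the number $g$ is bounded in terms of $\gamma$, $\Lambda_0$, $M_0$, and $\omega_0$.
\end{proposition}

\begin{proof}
Since $q\le1$, we have $h\ge-gy$. As $g\ge1/4$, it follows that
\[
1-\frac{q^2}{c^2}\ge\delta_0:=1-\frac{M^2}{1+(\gamma-1)M^2/8}\qquad\text{for }y\le-\tfrac12.
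\]
Take $\zeta=\sin(\pi\phi/\Phi)\min\{1,2(1+y)\}$ in \eqref{stability}. On $\Sf$ we have $dx=q^{-1}\cos\theta\,d\phi\ge d\phi/16$. Also, $A\nabla\phi\cdot\nabla\phi=q^2/\rho\le1$ and $|\D^+|\le3\Lambda$. Hence
\[
\frac{g\Phi}{32}-\pi\le\frac{6\pi^2\Lambda}{\Phi^2}+\frac{4\Lambda}{\delta_0},
\]
and \eqref{Phi} gives $g\le C(\delta_0^{-1}+\Lambda^{-2})$. Since $\delta_0\ge\max\{1-M^2,(\gamma-1)/(\gamma+7)\}$, only the case
\[
\gamma=1,\qquad\tfrac12\le M<1,\qquad\omega\le\omega_0
\]
remains.

In this case, multiply all lengths by $g$. Gravity becomes $1$, the bed moves to $y=-d$ with $d=g$, and the half-period becomes $L=g\Lambda$. We must bound $\min\{d,L\}$ in terms of $\omega_0$, so we may assume that $L$ is large. Note that $c\in(1,2]$ is constant, $\rho=e^{h/c^2}\ge e^{-y/c^2}$, and $p=c^2(\rho-1)$.

\emph{Step 1: a conserved flux.} By conservation of mass and horizontal momentum, there is a function $\Xi$ with
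\[
\Xi_y=\rho(c-u)^2,\qquad\Xi_x=\rho v(2c-u),\qquad\Xi|_\B=0.
\]
It is a relative of the flow force flux function of \cite{KLW}. We use $(\phi,\psi)\in[0,\Phi]\times[0,m]$ as coordinates on $\overline{\D^+}$. A direct computation gives
\begin{equation}\label{Xi}
\Xi_\phi=\frac{c^2\rho v}{q^2},\qquad\Xi_\psi=\frac{(c^2+q^2)\cos\theta-2cq}q\le\frac{(c-q)^2}q.
\end{equation}
The first identity shows that $\Xi=\Xi_0+c^2\eta$ on $\Sf$, where $\Xi_0>0$ is the value at the trough.

\emph{Step 2: $\Xi_0\le C$.} By Lemma~\ref{nondeg}, points of $\overline{\D^+}$ with $z\le\eps_1/16$ have $\phi\le x\le1/16$. So the same lemma gives $q\ge1/C$ on $\{\phi\ge1\}$. The maximum principle for \eqref{f eq} gives $|\rho v|\le1$. Define
\[
\chi(\phi,\psi):=\min\Big\{1,\ \Xi_0^{-1}\max_{0\le t\le\psi}\Xi(\phi,t)\Big\}.
\]
This Lipschitz function equals $0$ on $\B$ and $1$ on $\Sf$. By \eqref{Xi}, almost everywhere in $\{\phi\ge1\}$,
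\[
|\chi_\phi|\le\frac C{\Xi_0},\qquad0\le\chi_\psi\le\frac C{\Xi_0}\Big(1-\frac{q^2}{c^2}\Big),\qquad\text{and so}\quad\int_0^m\frac{\chi_\psi^2\,d\psi}{1-q^2/c^2}\le\frac C{\Xi_0}.
\]
Moreover, $m-\psi\le\int_y^\infty e^{(1/2-t)/c^2}\,dt\le7\rho$. Since $\rho\ge1$, this gives $\int_0^m\rho^{-2}\,d\psi\le14$.

In these coordinates, the right-hand side of \eqref{stability} is
\[
\iint\Big(\frac{\zeta_\phi^2}{\rho^2}+\frac{\zeta_\psi^2}{1-q^2/c^2}\Big)\,d\phi\,d\psi.
\]
Take $\zeta=\chi\sin(\pi(\phi-1)/(\Phi-1))$ for $\phi\ge1$ and $\zeta=0$ otherwise. Then
\[
\frac1{32}-\frac\pi{\Phi-1}\le C\Big(\frac1{(\Phi-1)^2}+\frac1{\Xi_0^2}+\frac1{\Xi_0}\Big).
\]
Since $\Phi\ge\eps_2L/2$, we conclude that $\Xi_0\le C$ for large $L$.

As $\Xi_y\ge0$, it follows that $0\le\Xi\le C$ throughout $\D$. Integrating $\Xi_y$ and $\Xi_x$, we obtain for all $x$ and all $-d\le y\le0$ that
\begin{equation}\label{two bounds}
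\int_{-d}^0e^{-t/4}(1-u(x,t))^2\,dt\le C,\qquad\int_0^L|v(t,y)|\,dt\le Ce^{y/4}.
\end{equation}

\emph{Step 3: the crest slows the flow at all depths.} We have $(1-\omega_0^2)/2\le H\le1/2$. Put $r=H/64$. For $0\le x\le r$, the disk of radius $r$ about $(x,0)$ lies below $\Sf$, by the slope bound. Lemma~\ref{barrier} with $\eps=r/16$ gives $h(x,0)\ge r^2/32$. On $y=0$ we have $1-u\ge(1-q^2)/2=h\ge0$. So there is $\delta=\delta(\omega_0)>0$ such that
\[
\int_0^X(1-u(x,0))\,dx\ge2\delta\qquad\text{for all }X\in[1,L].
\]
By the second bound in \eqref{two bounds}, there is $X_0=X_0(\omega_0)$ with the following property: if $L\ge X_0$, then $\int_{-d}^0|v(X,y)|\,dy\le\delta$ for some $X\in[1,X_0]$. The flow is irrotational and $v=0$ on $x=0$. Hence
\[
\int_0^X(1-u(x,y))\,dx\ge\delta\qquad\text{for all }y\in[-d,0].
\]
The Cauchy--Schwarz inequality and the first bound in \eqref{two bounds} now give
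\[
\frac{\delta^2}{X_0}\int_{-d}^0e^{-y/4}\,dy\le CX_0.
\]
This bounds $d$ in terms of $\omega_0$.
\end{proof}

\section{Global families of periodic waves}\label{bif section}

\subsection{Abstract operator equation}

Fix $\Lambda<\infty$ and $\beta\in(0,1)$, and put $k=\pi/\Lambda$. Let $\bar\rho(t)$ and $\bar c(t)$ be the density and sound speed at $h=-gt$. In \eqref{DJ}, substitute
\[
\psi=\kappa\int_{-1}^t\bar\rho,\qquad Y=t+w(x,t),\qquad-1\le t\le0,
\]
where the constant $\kappa>0$ is unknown. The Lagrangian becomes
\[
\mathsf W:=(1+w_t)\,G\Big(\frac{\kappa\bar\rho\sqrt{1+w_x^2}}{1+w_t},\,t+w\Big).
\]

Let $\mathscr X$ be the space of pairs $V=(w,\kappa-1)$, where $w\in C^{2+\beta}(\R\times[-1,0])$ is even and $2\Lambda$-periodic in $x$, with $w|_{t=-1}=0$ and $w(\Lambda,0)=0$. Let $\mathscr Y$ be the space of even periodic pairs in $C^\beta(\R\times[-1,0])\times C^{1+\beta}(\R)$. Let $\mathcal O\subset\mathscr X\times(0,\infty)\times(-1,1)$ be the open set of $(V,g,M)$ for which $\kappa>0$, $1+w_t>0$, and the argument of $G$ is everywhere in the subsonic range. Negative $M$ is allowed for convenience; only $M^2$ enters the equations.

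The map
\[
\F(V,g,M):=\big(\partial_x\mathsf W_{w_x}+\partial_t\mathsf W_{w_t}-\mathsf W_w,\ \mathsf W_{w_t}|_{t=0}\big)
\]
is real analytic from $\mathcal O$ to $\mathscr Y$. Its zeros are solutions of \eqref{euler} with $\eta=w(\cdot,0)$. The zeros with $V=0$ are the uniform flows of speed $1$.

By \eqref{hessian}, $\F_w$ is an elliptic oblique derivative problem, so it has Fredholm index $0$ when $w(\Lambda,0)$ is left free \cite{GT}. The constraint $w(\Lambda,0)=0$ lowers the index by one, and the unknown $\kappa$ raises it by one. Hence $\F_V$ has index $0$. So does the derivative with respect to $(V,g)$ of
\[
\Hh(V,g,M,\lambda):=\big(\F(V,g,M),\ 2g\,w(0,0)-\lambda\big).
\]
At a Stokes wave, $\lambda=1-\omega^2$.

Consider the second variation of $\iint\mathsf W$ with respect to $w$ on $(0,\Lambda)\times(-1,0)$, with Dirichlet conditions on the sides and the bottom. Let $\varsigma_1<\varsigma_2$ be its first two eigenvalues. By the min-max principle, they are continuous on $\mathcal O$. The first eigenfunction has a strict sign, and all others change sign.

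\begin{lemma}[Nodal property]\label{nodal}
Let $\mathcal N$ be the set of zeros of $\F$ with $w(0,0)>0$, and let $\mathcal Z\subset\mathcal N$ be the set of Stokes waves. Then
\[
\mathcal Z=\mathcal N\cap\{\varsigma_1=0\}=\mathcal N\cap\{\varsigma_2>0\}.
\]
In particular, $\mathcal Z$ is both open and closed in $\mathcal N$.
\end{lemma}

\begin{proof}
The Lagrangian does not depend on $x$. So at a point of $\mathcal N$, the function $w_x=v/u\not\equiv0$ is an eigenfunction with eigenvalue $0$. It has one sign exactly when $0$ is the first eigenvalue. That sign is negative, because $w(0,0)>w(\Lambda,0)$.
\end{proof}

\subsection{Local bifurcation}

We treat parts (a) and (c) of Theorem~\ref{global} together by letting $M=M(g)$. In part (a), $M(g)$ is constant. In part (c), $M(g)=\sqrt{\sigma/g}$ for $g>\sigma$. In both cases, $\bar\rho$ is nondecreasing and $\bar c^{-2}$ is nonincreasing in $g$.

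\begin{lemma}[Local curve]\label{local}
There is exactly one $g_*$ such that $\varsigma_1=0$ at $(0,g_*,M(g_*))$. Near this point, the elements of $\mathcal N$ with $M=M(g)$ form a continuous curve $\mathscr C_{\rm loc}\subset\mathcal Z$, parameterized by small $\lambda>0$. Along it, the derivative of $\Hh(V,g,M(g),\lambda)$ with respect to $(V,g)$ is invertible.
\end{lemma}

\begin{proof}
At $V=0$, the integrand of the second variation is
\[
\bar\rho\,\dot w_x^2+\frac{\bar\rho\,(\dot w_t^2-2g\dot w\dot w_t+g^2\bar c^{-2}\dot w^2)}{1-\bar c^{-2}}
=\frac{f_x^2}{\bar\rho}+\frac{f_t^2}{\bar\rho(1-\bar c^{-2})}-g\Big(\frac{f^2}{\bar\rho}\Big)_t,\qquad f:=\bar\rho\dot w.
\]
The Fourier mode with wave number $nk$, $n\ge1$, is therefore governed by the form
\[
\mathfrak q_n[f]:=\int_{-1}^0\Big(\frac{(f')^2}{\bar\rho(1-\bar c^{-2})}+\frac{n^2k^2f^2}{\bar\rho}\Big)dt-gf(0)^2,\qquad f(-1)=0.
\]
Let $N_n(g)$ be the minimum of the integral subject to $f(0)=1$. It is strictly increasing in $n$ and nonincreasing in $g$. The form $\mathfrak q_n$ has a kernel exactly when $N_n(g)=g$, and $\varsigma_1$ has the sign of $N_1(g)-g$.

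By the Cauchy--Schwarz inequality,
\[
N_1(g)\ge\Big(\int_{-1}^0\bar\rho(1-\bar c^{-2})\,dt\Big)^{-1}=\frac g{P(g)-R(g)+1}.
\]
So $N_1(g)>g$ whenever $P(g)<R(g)$. This holds if $g<1$, since $P(g)\le gR(g)$. It also holds if $\gamma=1$ and $M(g)^2=\sigma/g>1-e^{-\sigma}$. Under our hypotheses, $N_1(g)=g$ therefore has a unique root $g_*$. Let $f_*$ be the corresponding minimizer.

Next consider an $x$-independent element $(\dot w,\dot\kappa)$ of the kernel, for the moment without the constraint on $\dot w(0)$. The linearized equations say that the velocity perturbation $\dot u$ is constant and equal to $-g\dot w(0)$. Linearizing $\rho u(1+w_t)=\kappa\bar\rho$ gives
\[
(\bar\rho\dot w)_t=\bar\rho\big(\dot\kappa-(1-\bar c^{-2})\dot u\big).
\]
Since $\dot w(-1)=0$, there is exactly one such pair for each value of $\dot w(0)$.

It follows that the kernel of $\mathscr L:=\F_V(0,g_*,M(g_*))$ is one-dimensional. It is spanned by an element $V_*$ with
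\[
w_*=f_*(t)\cos(kx)/\bar\rho(t)+w_0(t),\qquad w_0(0)=1.
\]
Note that $w_*(0,0)=2$.

The linearization in $w$ is symmetric, and $\F_\kappa$ is independent of $x$. So the range of $\mathscr L$ is annihilated by the Green pairing with $f_*\cos(kx)/\bar\rho$. Pairing $\partial_g\mathscr L\,V_*$ with this function gives a nonzero multiple of $(\partial_g\mathfrak q_1)[f_*]$. Here the $g$-dependence of the substitution $f=\bar\rho\dot w$ contributes nothing, because $f_*$ lies in the kernel of $\mathfrak q_1$. The monotonicity of the coefficients gives $(\partial_g\mathfrak q_1)[f_*]\le-1$. Hence $\partial_g\mathscr L\,V_*$ is not in the range of $\mathscr L$.

By the Crandall--Rabinowitz theorem \cite{CR}, the nontrivial zeros near $(0,g_*)$ form a smooth curve with $V=\eps V_*+O(\eps^2)$. Since $w_*(0,0)\ne0$, we may use $\lambda$ as the parameter. Near the bifurcation point $\varsigma_2>0$, so the half with $\lambda>0$ lies in $\mathcal Z$.

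Finally, the map $(\tilde V,g)\mapsto\lambda^{-1}\Hh(\lambda\tilde V,g,M(g),\lambda)$ extends analytically to $\lambda=0$. There, at $\tilde V=V_*/(4g_*)$ and $g=g_*$, its derivative is
\[
(\dot V,\dot g)\mapsto\Big(\mathscr L\dot V+\frac{\dot g}{4g_*}\,\partial_g\mathscr L\,V_*,\ 2g_*\dot w(0,0)+\frac{\dot g}{g_*}\Big).
\]
This operator is injective and has index $0$, so it is invertible. Invertibility persists for small $\lambda>0$.
\end{proof}

\subsection{Compactness and proof of Theorem~\ref{global}}

\begin{lemma}[Compactness]\label{compact}
A sequence in $\mathcal Z$ with $\sup|M_n|<1$ and $\inf\omega_n>0$ has a subsequence that converges in $\mathcal O$. The limit either lies in $\mathcal Z$, or has $V=0$ and $\varsigma_1=0$.
\end{lemma}

\begin{proof}
By Lemma~\ref{froude} and Proposition~\ref{gbound}, $g_n$ stays in a compact subset of $(0,\infty)$. We also have $\omega_n\le m_n\le\fm(1)$, so the same is true of $\kappa_n=m_n/\fm(1)$. Theorem~\ref{apriori} bounds $w_n$ in $C^3$, and it keeps the sequence away from $\partial\mathcal O$ because $\omega_n\le u_n\le q_n\le1$. So a subsequence converges to a zero of $\F$ with $\varsigma_1=0$.

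If $\lim\omega_n<1$, the limit lies in $\mathcal Z$ by \eqref{height} and Lemma~\ref{nodal}. Otherwise it has $\uu\equiv(1,0)$ and $\eta\equiv0$, which means that $V=0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{global}]
\emph{Parts \textup{(a)} and \textup{(c)}.} Apply Theorem~\ref{cww} with $X=(V,g)$, $X_*=(0,g_*)$, and
\[
\mathcal U=\{(V,g):(V,g,M(g))\in\mathcal O,\ w(0,0)>0\}.
\]
By Lemmas~\ref{nodal} and \ref{local}, the resulting curve lies in $\mathcal Z$. If $N(s_n)$ is bounded, then $\omega(s_n)$ stays away from $0$ and $M(s_n)$ stays away from $1$. So Lemma~\ref{compact} rules out loss of compactness, and $N(s)\to\infty$.

Suppose that $\min\{\omega,1-M\}$ is bounded away from $0$ along some sequence $s_n\to\infty$. By Lemma~\ref{compact}, a subsequence converges. The limit is not in $\mathcal Z$, since $N(s_n)\to\infty$. So it is the bifurcation point. Lemma~\ref{local} then places these points on $\mathscr C_{\rm loc}$ for large $n$, contrary to Theorem~\ref{cww}. Thus $\min\{\omega,1-M\}\to0$, which proves (a).

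In (c), Lemma~\ref{froude} gives $M^2=\sigma/g\le4\sigma$. So $\omega\to0$ if $\sigma<1/4$. On the other hand, $g>\sigma$. If $\gamma=1$ and $\sigma$ exceeds the bound of Proposition~\ref{gbound} for $\omega_0=1/2$, then $\omega>1/2$ on the whole curve. Hence $M\to1$.

\emph{Part \textup{(b)}.} Restrict $\Hh$ to an open subset of $\mathcal O$ that meets $\F^{-1}(0)$ exactly in $\mathcal Z$. By Lemma~\ref{compact}, its zero set over any compact set of parameters $(\lambda,M)\in(0,1)\times(-1,1)$ is compact. By Lemmas~\ref{local} and \ref{compact}, for $M=0$ and small $\lambda$ there is exactly one zero, and it is nondegenerate. Hence the mod $2$ degree at $M=0$ is $1$ for every $\lambda\in(0,1)$.

Fix $\lambda=1-\omega^2$, and let $\mathcal Z_\lambda$ be the locally compact set of zeros with $0\le M<1$. Suppose that every component of $\mathcal Z_\lambda$ that meets $\{M=0\}$ is compact. By Whyburn's separation lemma \cite{Whyburn}, the compact set $\mathcal Z_\lambda\cap\{M=0\}$ then has a compact, relatively open neighborhood in $\mathcal Z_\lambda$. That neighborhood contains no points with $M$ near $1$. Homotopy invariance, applied near it, would make the degree at $M=0$ vanish. So some component that meets $\{M=0\}$ is not compact. By Lemma~\ref{compact}, $\sup M=1$ on it.

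The assertion about convergence to an extreme wave follows from Propositions~\ref{limit} and \ref{corner} below.
\end{proof}

\section{Extreme, solitary, and sonic waves}\label{limit section}

\subsection{Limits of Stokes waves}

\begin{proposition}[Limits]\label{limit}
Consider Stokes waves with
\[
(M_n,\Lambda_n,\omega_n)\to(M,\Lambda,\omega)\in[0,1]\times(0,\infty]\times[0,1).
\]
Along a subsequence, $g_n\to g$, $\eta_n\to\eta$ locally uniformly, and $\uu_n\to\uu$ almost everywhere. The limit is a weak solution that satisfies \eqref{height} and the bounds of Proposition~\ref{slope} and Lemmas~\ref{froude} and \ref{nondeg}.

The limit is smooth and subsonic, with locally smooth convergence, at all points of $\overline\D$ with $z>0$ such that
\begin{equation}\label{good}
M<1,\qquad\text{or}\quad y>0,\qquad\text{or}\quad\gamma>1\text{ and the point is not on }\Sf.
\end{equation}
The only possible points with $z=0$ are the crests, when $\omega=0$.
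\end{proposition}

\begin{proof}
Lemma~\ref{froude} and Proposition~\ref{gbound} let us assume that $g_n\to g\in[1/4,\infty)$. The functions $\eta_n$, $\phi_n$, and $\psi_n$ are uniformly Lipschitz, so we may assume that they converge locally uniformly. The last claim follows from the first bound in Lemma~\ref{nondeg}.

Near a point with $z>0$, the second bound in that lemma keeps $u_n$ away from $0$. Near a point satisfying \eqref{good}, $q_n/c_n$ stays away from $1$. In the three cases this follows, respectively, from $q_n/c_n\le M_n$, from $q_n^2\le1-2g_ny$, and from $c_n^2-q_n^2\ge(\gamma-1)h_n$ together with Lemma~\ref{barrier}. Lemma~\ref{reg} now gives smooth convergence near all these points.

For $M=1$, we obtain convergence elsewhere by a simple form of the subsonic-sonic compactness argument of \cite{CDSW}. For $0\le\zeta\in C_c^\infty(\D)$, conservation of mass gives
\[
\int\zeta\,(\rho_n\uu_n-\rho_l\uu_l)\cdot(\uu_n-\uu_l)=-\int(\phi_n-\phi_l)\,\nabla\zeta\cdot(\rho_n\uu_n-\rho_l\uu_l)\longrightarrow0
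\]
as $n,l\to\infty$. The values of $\uu_n$ lie within $o(1)$ of the closed disk $\{|\uu|^2\le\min\{1,2gz\}\}$. Consider the map $\uu\mapsto\rho\uu$ at fixed $y$ and the limiting parameters. Its Jacobian $\rho(I-c^{-2}\uu\otimes\uu)$ is positive definite inside this disk, so the map is strictly monotone on the closed disk. The corresponding maps for finite $n$ converge to it uniformly. It follows that $\uu_n$ is locally Cauchy in measure, and a subsequence converges almost everywhere.

Dominated convergence gives \eqref{weak}, and the bounds pass to the limit.
\end{proof}

\subsection{The corner}

We use a Weiss-type monotonicity formula, following V\u arv\u aruc\u a and Weiss \cite{VW} and, in the compressible case, Du and Yang \cite{DY}. Our estimates make the argument short, and they give the limit of the slope itself and not only that of the secants.

\begin{proposition}[Stokes corner]\label{corner}
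If $\omega=0$, the limit in Proposition~\ref{limit} satisfies $\eta'(x)\to\mp1/\sqrt3$ as $x\to0^\pm$.
\end{proposition}

\begin{proof}
Move the origin to the crest, so that $z=-y$. Put $\Psi=m-\psi$, $\D_r=\D\cap B_r$, and $\Sigma_r=\D\cap\partial B_r$. In $\D_r$, for small $r$,
\[
q^2+h=O(r),\qquad\rho=1+O(r),\qquad p=gz-\tfrac12|\nabla\Psi|^2+O(r^2),\qquad\Psi=O(r^{3/2}).
\]
In particular, the crest is a stagnation point.

With $X=(x,y)$, the momentum equation gives
\[
\nabla\cdot\big(\rho(\uu\cdot X)\uu+pX\big)=\rho q^2+2p+g\rho z,
\]
and this vector field has no flux through $\Sf$. Also, $\nabla\cdot(\Psi\nabla\Psi/\rho)=|\nabla\Psi|^2/\rho$. Integrating both identities over $\D_r$ yields
\begin{align*}
r\int_{\Sigma_r}\big(|\nabla\Psi|^2+2gz-2\Psi_r^2\big)&=6\int_{\D_r}gz+O(r^4),\\
\int_{\D_r}|\nabla\Psi|^2&=\int_{\Sigma_r}\Psi\Psi_r+O(r^4).
\end{align*}
Hence the bounded function
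\[
\mathcal W(r):=\frac1{r^3}\int_{\D_r}\big(|\nabla\Psi|^2+2gz\big)-\frac3{2r^4}\int_{\Sigma_r}\Psi^2
\]
satisfies, for almost every small $r$,
\[
\mathcal W'(r)=\frac2{r^3}\int_{\Sigma_r}\Big(\Psi_r-\frac{3\Psi}{2r}\Big)^2+O(1).
\]
It follows that $|X|^{-3}(\Psi_r-3\Psi/(2|X|))^2$ is integrable near the origin.

Given $r_n\to0$, consider $r_n^{-3/2}\Psi(r_nX)$ and $Z(r_nx)/r_n$. They solve the same problem with $M^2$ replaced by $r_nM^2$ and with Bernoulli constant $0$. Lemmas~\ref{nondeg} and \ref{reg} show that a subsequence converges, smoothly up to the boundary away from the origin, to a pair $(\Psi_0,Z_0)$ with $\eps_1|x|\le Z_0\le16|x|$.

The function $\Psi_0$ is harmonic in $\{z>Z_0(x)\}$ and vanishes on the boundary. It is positive in that domain, by the lower bound on $u$. The integrability above shows that its extension by zero is homogeneous of degree $3/2$. So the domain is a symmetric sector, and its opening must be $2\pi/3$. Thus $Z_0=|x|/\sqrt3$. The convergence is $C^1$ near $x=\pm1$, and the sequence $r_n$ was arbitrary, so the claim follows.
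\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem~\ref{main}]
By Theorem~\ref{global}(a), there is a Stokes wave for every $(M_n,\Lambda_n,\omega_n)\in[0,1)\times(0,\infty)\times(0,1)$. Choose such parameters converging to $(M,\Lambda,\omega)$, and apply Propositions~\ref{limit} and \ref{corner}. It remains to prove the far-field limit when $\Lambda=\infty$, and the strict monotonicity of $\eta$.

\emph{The far field.} Let $\Lambda=\infty$. As $x\to\infty$, the profile $\eta$ decreases to some $\eta_\infty\ge0$. The compactness argument of Proposition~\ref{limit} applies equally to the translates of the limiting wave by $x_0\to\infty$. Since $\psi$ is bounded and nondecreasing in $x>0$, any limit of these translates has $v=0$. Being irrotational, it has constant speed $U\le1$. If $M<1$ or $\eta_\infty>0$, the convergence is smooth near $\Sf$, and so $U^2=1-2g\eta_\infty$. In these cases, $m=\fm(U)$ and $S=\fs(U)$.

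Suppose first that $M<1$. The convergence is then smooth on the whole strip, so \eqref{stability} holds for this uniform flow and all compactly supported $\zeta$ that vanish on $\B$. Take $\zeta=\alpha(x/L)f(y)$, where $\alpha\in C_c^\infty(\R)$, $f(-1)=0$, and $f'=\rho(1-U^2/c^2)$. Letting $L\to\infty$, we obtain
\[
U^2\ge gf(\eta_\infty)=P(h_U)-U^2\big(R(h_U)-1\big).
\]
By \eqref{laminar}, this says that $\fm'(U)\le0$, and hence $\fm'<0$ on $(U,1]$. But $\fm(U)=m\le\fm(1)$ by Lemma~\ref{froude}. Therefore $U=1$ and $\eta_\infty=0$. In particular, $m=\fm(1)$ and $S=\fs(1)$.

Now suppose that $M=1$. Having chosen $M_n$ and $\omega_n$, the previous case lets us choose $\Lambda_n\ge n$ so that the mass flux and flow force of the $n$th wave are within $1/n$ of those of its uniform flow of speed $1$. The limit then has $m=\fm(1)$ and $S=\fs(1)$.

If $\eta_\infty>0$, then $U<1$, $\fm(U)=\fm(1)$, and $\fs(U)=\fs(1)$. By \eqref{laminar}, $\fm'$ changes sign exactly once in $(U,1)$, from positive to negative, say at $U_c$. Then
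\[
0=\fs(1)-\fs(U)=\int_U^1(t-U_c)\,\fm'(t)\,dt<0,
\]
which is impossible. So $\eta_\infty=0$. By \eqref{mono}, the flux through $-1<y<0$ is strictly increasing in $U\le1$. Thus $m=\fm(1)$ forces $U=1$.

\emph{Strict monotonicity.} Let $\Omega=\D^+$ if $M<1$, and $\Omega=\D^+\cap\{y>0\}$ if $M=1$. In this connected set, $f=-\rho v$ is a nonnegative solution of the elliptic problem \eqref{f eq}. It is not identically zero, since $\eta$ decreases from $H>0$ to $0$. The strong maximum principle and Hopf's lemma give $f>0$ on the corresponding part of $\Sf^+$. That is, $\eta'<0$ there.

Finally, $q/c\le M$ in $\D$, and $q/c=M\sqrt{1-2g\eta}$ on the smooth part of $\Sf$. This gives the statements about the Mach number.
\end{proof}

\end{document}
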